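\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\sT}{\mathsf T}
\newcommand{\sa}{\mathsf a}
\DeclareMathOperator{\re}{Re}

\title{Extensive space-time chaos in the three-dimensional Navier-Stokes equations with Kolmogorov forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper proves that the three-dimensional Navier-Stokes equations driven by the Kolmogorov force are chaotic in both space and time. For intervals of Reynolds numbers arbitrarily close to the instability threshold $\sqrt2$, and a fixed periodic cross-section, the topological entropy near the laminar flow is comparable to the spanwise length of the box. On the infinite cylinder, a family of global smooth solutions factors onto the two-dimensional Bernoulli shift. The main step is the construction of a steady front with three neutral localized modes, whose resonant interaction moves the front chaotically in both directions. We then show that arbitrarily many such fronts can be steered independently for all time. The proof uses no computer assistance.
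\end{abstract}

\begin{center}
{\bf \small Mathematics Subject Classification (2020)}\\
{\small 35Q30 $\cdot$ 37L10 $\cdot$ 37B40 $\cdot$ 76E30 $\cdot$ 76F20}
\end{center}

\section{Introduction}

Describing the long-time dynamics of a viscous fluid is a main motivation for the rigorous study of parabolic PDEs. Cadiot and Lessard \cite{CL}, for instance, name global three-dimensional flows and connecting orbits as the next targets of their Fourier-Chebyshev integrator. Computer-assisted methods have produced periodic Navier-Stokes flows \cite{BBLV} and symbolic dynamics for the Kuramoto-Sivashinsky equation \cite{WZ}. Very recently, Cadiot \cite{C} proved that the planar Kolmogorov flow has a transverse homoclinic orbit, and lifted it to higher dimensions. These results concern a fixed box, and the chaos they exhibit is that of an ordinary differential equation. A fluid is expected to do more. Distant regions should be chaotic independently of each other, so that the entropy is proportional to the volume. This property, called extensivity, goes back to Ruelle \cite{R}. Upper bounds of this order are classical \cite{R,CE}. Lower bounds are known for coupled map lattices \cite{BS} and for a few model equations, such as a forced Swift-Hohenberg equation \cite{ZM} and a perturbed quintic Ginzburg-Landau equation \cite{TZ}. We know of no such bound in the literature for the Navier-Stokes equations.

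The present paper establishes extensivity for the Kolmogorov flow
\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u+\nabla p=\Delta u+R\sin(y)\,e_1,\qquad \nabla\cdot u=0,
\end{equation}
where $u=u(t,x,y,z)\in\R^3$. The laminar solution $U=R\sin(y)e_1$ loses stability on large domains at the Reynolds number $R=\sqrt2$ \cite{MS}. We write $\T_n^2=(\R/2\pi n\Z)^2$, and we call a solution \emph{entire} if it is smooth and defined for all $t\in\R$.

\begin{theorem}\label{main}
For every $\eta>0$ there are $n\in\mathbb N$ and a nonempty open interval $I\subset(\sqrt2,\sqrt2+\eta)$ with the following property. For each $R\in I$, there are $c,C,T,L_0>0$ and a vector field $\varphi\in C_c^\infty(\T_n^2\times\R)$ such that:
\begin{itemize}
\item[(a)] For every $\ell\ge L_0$ and every array $\omega:\Z^2\to\{-1,1\}$, equation \eqref{NS} has an entire solution on $\T_n^2\times\R$ with $|u-U|\le\eta$ and
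\[
\omega_{i,k}\int u(kT,x,y,z+i\ell)\cdot\varphi(x,y,z)\,dx\,dy\,dz\ge1\qquad\text{for all }(i,k)\in\Z^2.
\]
\item[(b)] For $L\ge L_0$, let $\mathcal K_L$ be the compact invariant set filled by the entire mean-zero solutions on $\T_n^2\times\R/L\Z$ with $|u-U|\le\eta$. Then
\[
cL\le h_{\rm top}(\mathcal K_L)\le CL.
\]
\end{itemize}
\end{theorem}

Thus one bit can be prescribed freely in each cell of a space-time grid. Reading the signs of the integrals in (a) gives a factor map onto the shift on $\{-1,1\}^{\Z^2}$, and the space-time entropy in the sense of \cite{CE,TZ} is positive.

The force in \eqref{NS} is a single Fourier mode and does not depend on $t$ or $z$. It can neither create separate chaotic cells nor hold them in place, so the flow has to do both. We choose a lattice of wave vectors carrying one weakly unstable roll and a family of very long, almost neutral waves. The roll forms a steady front in $z$, which we call a kink. It damps the long waves everywhere except near the center of the kink, where its amplitude vanishes. We prove that the $j$-th long wave is governed there by the harmonic oscillator
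\begin{equation}\label{osc}
H_j=-D_0\partial_Z^2+\frac{\rho^2Z^2}{D_0(j^2-\theta^2)}-\nu j^2+\beta j^4 ,
\end{equation}
where $\nu,\rho,\theta$ are determined by $R$ and by the lattice. These three parameters can be tuned so that $H_1,H_2,H_3$ all have a kernel. The three localized modes then interact chaotically, and their parities are such that they push the kink in either direction.

The closest earlier work is that of Turaev and Zelik \cite{TZ}. From it we take the idea of using the internal chaos of localized structures to arrest their drift, for which we give a direct proof adapted to fronts. The continued fractions come from Meshalkin and Sinai \cite{MS}, and the long-wave expansions are rigorous forms of calculations in the spirit of Sivashinsky \cite{S}. Localized chaos associated with kinks was observed numerically in the planar Kolmogorov flow, in a different regime, by Lucas and Kerswell \cite{LK}. The main new ingredient is the reduction to \eqref{osc} and the chaotic kink that it produces.

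In Section \ref{sec:setup}, we reduce Theorem \ref{main} to an assumption about one kink. In Section \ref{sec:coef}, we compute the dispersion relation and the interaction coefficients. In Section \ref{sec:kink}, we construct the kink and verify the assumption. The Appendix constructs a horseshoe for a three-dimensional ODE.

\section{Set-up, steering of kinks and entropy bounds}\label{sec:setup}

Let $\Gamma\subset\R^2$ be a lattice containing $(0,1)$, and let $\T_\Gamma$ be the torus whose Fourier frequencies are the points of $\Gamma$. On $\T_\Gamma\times\R$ we consider real divergence-free fields that have zero mean on each cross-section and are invariant under the rotation by $\pi$ about the $z$-axis. If a tensor $\sT$ has this symmetry, the cross-sectional mean of $\operatorname{div}\sT$ is parallel to $e_3$, and so is a gradient. Hence the class is invariant. Moreover, $\cD=-\mathbb P\operatorname{div}$, with $\mathbb P$ the Leray projector, involves only the nonzero frequencies of $\Gamma$. Its symbol is therefore analytic in a strip in the $z$-frequency, and it acts on spaces with small exponential weights.

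Write $u\odot v=u\otimes v+v\otimes u$. From now on $u$ denotes the deviation from $U$, so that
\[
\partial_tu=\mathcal N(u):=\cL u+\tfrac12\cD(u\odot u),\qquad \cL u=\Delta u+\cD(U\odot u).
\]
Let $\mathcal T$ be a translation of $\T_\Gamma$ of order two which preserves $U$. A \emph{kink} is a smooth steady state $u_*$ that converges exponentially, with its derivatives, to nonzero $z$-independent states $u_\pm$ as $z\to\pm\infty$, where $u_-=\mathcal Tu_+$. Its linearization is the sectorial operator $\cA=\cL+\cD(u_*\odot\cdot\,)$.

\begin{assumption}\label{ass}
The number $R$, the lattice $\Gamma$ and a kink with $|u_*|\le\eta/2$ depend continuously on a parameter in a closed ball $\mathcal P$. There is a continuous map $(\lambda_1,\lambda_2,\lambda_3):\mathcal P\to\R^3$, nonzero on $\partial\mathcal P$, whose image is a neighborhood of $0$. At each zero of this map, the spectrum of $\cA$ on $i\R$ is an isolated eigenvalue $0$ of multiplicity four. For nearby parameters, the equation on the center manifold reads, in linear spectral coordinates $(w,\zeta)\in\R^3\times\R$,
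\begin{equation}\label{cm}
\begin{aligned}
\dot w_j&=\lambda_jw_j+c_jw_kw_l+O(|w|^3+|\zeta||w|+\zeta^2),\qquad\{j,k,l\}=\{1,2,3\},\\
\dot\zeta&=c_0w_1^2w_2+O(|w|^4+|\zeta||w|^2+\zeta^2),
\end{aligned}
\end{equation}
with $c_0\ne0$ and $c_1c_2>0>c_1c_3$.
\end{assumption}

\begin{theorem}\label{crit}
Under Assumption \ref{ass}, statements (a) and (b) of Theorem \ref{main} hold, with $\T_\Gamma$ in place of $\T_n^2$, on a nonempty open subset of $\mathcal P$.
\end{theorem}

\subsection{Steering a weakly coupled system}

The model for \eqref{cm}, in which $\zeta$ describes the displacement of the kink, is
\begin{equation}\label{top}
\dot w_1=\mu_1w_1+w_2w_3,\quad \dot w_2=\mu_2w_2+w_1w_3,\quad \dot w_3=\mu_3w_3-w_1w_2,\quad \dot\zeta=w_1^2w_2.
\end{equation}

\begin{lemma}\label{horse}
For some $(\mu_1,\mu_2,\mu_3)$, the $w$-equations have a hyperbolic set $\mathcal H$ which is a suspension of the full two-shift and contains periodic orbits $\gamma_\pm$ with $\pm\oint_{\gamma_\pm}w_1^2w_2\,dt>0$.
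\end{lemma}

We prove this in the Appendix, and fix these $\mu_j$. Products carry the maximum norm.

\begin{lemma}\label{steer}
There are a ball $\mathcal B\subset\R^4$ and $T,\varepsilon_0>0$, independent of $N$, with the following property. If a vector field is $\varepsilon_0$-close in $C^1(\mathcal B^N)$ to the product of $N$ copies of \eqref{top}, then for all signs $\omega_{i,k}$ it has a forward orbit in $\mathcal B^N$ with $\omega_{i,k}\zeta_i(kT)\ge1$ for $1\le i\le N$ and $k\ge1$.
\end{lemma}

\begin{proof}
The flow of \eqref{top} and the translations in $\zeta$ generate an $\R^2$-action preserving $M=\mathcal H\times\R$. Over $M$ there is an invariant splitting $E^u\oplus E^s\oplus E^c$, with $E^c$ tangent to the action. Choose the norm so that the flow is isometric on $E^c$. Fix $t_0$ such that the time-$t_0$ map $f$ expands $E^u$ and contracts $E^s$ by a factor of at least $4$.

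A \emph{plaque} at $p\in M^N$ is the graph, centered at $p$, of a $1$-Lipschitz map $h$ from the $\varrho$-ball of $\bigoplus E^u_{p_i}$ to $\bigoplus(E^s_{p_i}\oplus E^c_{p_i})$ with $|h(0)|\le\varrho$. Take $\varepsilon_0\ll\varrho\ll1$. Near a plaque, the perturbed time-$t_0$ map differs from the affine approximation of the product map by $o(\varrho)$ in size and $o(1)$ in Lipschitz constant, uniformly in $N$. So the image of the plaque contains a $\frac13$-Lipschitz graph over the $3\varrho$-ball at $(f(p_i))_i$. Its stable component is at most $\varrho/2+o(\varrho)$ and its center component is $O(\varrho)$.

Now choose any $p_i'\in M$ on the strong unstable curve of $f(p_i)$, within distance $\varrho$. Move $p_i'$ by an element of size $O(\varrho)$ of the $\R^2$-action, so as to cancel the center component of the graph above $p'$ up to $o(\varrho)$. By continuity of the splitting, the image contains a plaque at the resulting point. We may thus make one unstable jump of size $\varrho$ per site and per step. The price is an $O(\varrho)$ shift in $\zeta$ and along the flow, which does not change the orbit of $\mathcal H$ being followed.

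Such a jump lets us keep a fixed number of future symbols and replace all the later ones. It therefore puts a site on the stable manifold of $\gamma_+$ or of $\gamma_-$, as we please, with a uniformly bounded transient. If no other jump is made during $n_0$ steps, the $\zeta$-coordinate of the base point changes by $n_0(t_0v_\pm+O(\varrho))+O_\varrho(1)$, where $v_-<0<v_+$ are the mean drifts of $\gamma_\pm$. Fix $\varrho$ small and then $n_0$ large. In each block of $n_0$ steps, we can move every $\zeta_i$ in a direction of our choice by an amount in $[1,C_1]$, for a constant $C_1\ge2$.

Start from $\zeta_i=0$. During $[(k-1)T,kT]$, always move $\zeta_i$ toward $2C_1\omega_{i,k}$. If $T$ consists of at least $5C_1$ blocks, the base point ends within $C_1$ of this target. All plaques stay in a fixed $\mathcal B^N$. Their preimages form a nested sequence of nonempty compact sets, and a point of the intersection gives the orbit.
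\end{proof}

\subsection{Proof of Theorem \ref{crit}}

We use the center manifold theorem in its Lyapunov-Perron form \cite[Chapter 2]{HI}. Its hypotheses are a sectorial linear part, whose spectrum on $i\R$ is isolated and of finite multiplicity, and a smooth lower-order nonlinearity made small by a cutoff. The bounds it gives depend only on the semigroup estimates and on the bounds for the nonlinearity. Let $X^s$ be the space of $H^s$ fields in our class with weight $\cosh(\alpha z)$. For small $\alpha>0$, conjugation by the weight is a small relatively bounded perturbation of $\cA$. So the theorem applies in $X^2$, with nonlinearity in $X^1$.

\emph{One kink.} By the sign conditions, rescaling the coordinates gives $(c_0,c_1,c_2,c_3)=(1,1,1,-1)$. Choose parameters with $\lambda_j=\tau\mu_j$ and let $\tau\downarrow0$ along a sequence for which they converge. In the variables $w/\tau$, $\zeta/\tau^2$, $\tau t$, system \eqref{cm} converges to \eqref{top} in $C^1(\mathcal B)$. Fix a small $\tau$ for which the distance is less than $\varepsilon_0/2$. This remains true on an open set of parameters.

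\emph{Many kinks.} Put $u_i=\mathcal T^i(u_*+v_i)(z-i\ell/2)$ and $P_i=\mathcal T^iu_+$, with $(v_i)\in\ell^\infty(\Z;X^2)$. Then $u_i$ joins $P_{i-1}$ to $P_i$. Define
\[
u=u_0+\sum_{i>0}(u_i-P_{i-1})+\sum_{i<0}(u_i-P_i).
\]
Since $\mathcal N$ is quadratic and $\mathcal N(P_i)=0$, adding one front at a time gives
\[
\mathcal N(u)=\sum_i\mathcal N(u_i)+\sum_{i<j}\cD\big((u_i-P_i)\odot(u_j-P_{j-1})\big).
\]
Split each tensor in the last sum with a smooth cutoff midway between kinks $i$ and $j$. Assign the left piece to $i$ and the right piece to $j$. Each piece is $O(e^{-\alpha(j-i)\ell/4})$ in the weighted norm centered at its kink. Hence $u$ is an exact solution whenever
\[
\partial_tv_i=\cA v_i+\tfrac12\cD(v_i\odot v_i)+E_i(v),\qquad i\in\Z,
\]
where $E:\ell^\infty(X^2)\to\ell^\infty(X^1)$ is a quadratic polynomial with coefficients $O(e^{-\alpha\ell/4})$.

Restrict to $2N$-periodic sequences and cut off each $v_i$ separately. The linear part is diagonal, so the center manifold over $(\R^4)^{2N}$ is bounded in $C^{1,1}$ uniformly in $N$. It is $O(e^{-\alpha\ell/4})$-close in $C^0$ to the product of the one-kink manifolds, and hence close in $C^1$ by interpolation. For $\ell\ge L_0$, with $L_0$ independent of $N$, Lemma \ref{steer} therefore applies. Since $\tau$ is small, the cutoffs are inactive on the resulting orbits and $|u|\le\eta$.

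The coordinate $\zeta_i$ is the $L^2$ product of $v_i$ with a fixed field. Approximate this field in $L^2$ by $\varphi\in C_c^\infty$ with $\int\varphi\cdot u_*=0$, which is possible because $u_*\notin L^2$. On the support of $\varphi$ we have $u(z+i\ell)=u_*+v_{2i}+o(1)$ as $\ell\to\infty$. After rescaling $\varphi$ and $T$ and increasing $L_0$, we get the inequalities of (a) for $k\ge1$ and all arrays that are $N$-periodic in $i$, with solutions of period $N\ell$. The bounds on these solutions are uniform. Shifting time and using parabolic compactness gives all $k\in\Z$, and letting $N\to\infty$ proves (a).

\emph{Entropy.} Take $N=\lfloor L/L_0\rfloor$ and $\ell=L/N$. For each $k$, we have found $2^{Nk}$ orbits in $\mathcal K_L$, any two of which are separated at one of the times $T,\dots,kT$ by a distance independent of $k$. Hence $h_{\rm top}(\mathcal K_L)\ge N\log2/T\ge cL$.

Conversely, parabolic smoothing shows that $\mathcal K_L$ is compact, and bounded in $W^{1,\infty}$ uniformly in $L$. The energy estimates for the difference $v$ of two of its solutions give $\|v(1)\|_{H^1}\le C_2\|v(0)\|_{L^2}$, with $C_2$ independent of $L$. There are $O(L)$ Fourier modes of frequency at most $8C_2$. So the time-one image of a subset of $\mathcal K_L$ of $L^2$-diameter $\varrho$ is covered by $e^{CL}$ sets of diameter $\varrho$. Iterating gives $h_{\rm top}(\mathcal K_L)\le CL$. This argument works for any fixed cross-section. \qed

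\section{Computation of the dispersion relation and of the interaction coefficients}\label{sec:coef}

For $K=(k,\kappa)$ with $k=(k_1,k_2)$, let $\cL(K)$ be the restriction of $\cL$ to divergence-free fields $e^{i(k_1x+k_2y+\kappa z)}f(y)$ with $f$ of period $2\pi$. It depends on $k_2$ only modulo $1$, and we take $|k_2|\le\frac12$. We write $k$ for $(k,0)$.

\subsection{The spectrum of $\cL(K)$}

If $k_1=0$, the problem is triangular and its eigenvalues are at most $-|K|^2$. Let $k_1\ne0$. If an eigenfunction has $u_2=0$, its $y$-vorticity solves an advection-diffusion equation, so $\re\lambda\le-|K|^2$. We call these the Squire eigenvalues. Otherwise, $u_2$ solves the Orr-Sommerfeld equation $\lambda\Delta u_2+ik_1R\sin y\,(\Delta+1)u_2=\Delta^2u_2$. Put $a^2=k_1^2+\kappa^2$, $b_s=a^2+(k_2+s)^2$ and $\chi=k_1R/2$. The Fourier coefficients $v_s$ of $u_2$ satisfy
\begin{equation}\label{OS}
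(\lambda+b_s)b_sv_s+\chi\big[(b_{s-1}-1)v_{s-1}-(b_{s+1}-1)v_{s+1}\big]=0.
\end{equation}
Define $F_s$, and the continued fractions $\tilde F_s$ for $\pm s\ge1$, by
\[
F_s=\frac{b_s-1}{b_s(b_s+\lambda)},\qquad \tilde F_s=\frac{F_s}{1+\chi^2F_s\tilde F_{s\pm1}}.
\]
Eliminating the two decaying tails of \eqref{OS} gives
\begin{equation}\label{disp}
\lambda=-b_0+\chi^2\,\frac{1-b_0}{b_0}\,(\tilde F_1+\tilde F_{-1}).
\end{equation}

\begin{lemma}\label{stable}
If $R=\sqrt2$ and $K\ne0$, all eigenvalues of $\cL(K)$ have negative real part.
\end{lemma}

\begin{proof}
Suppose $\re\lambda\ge0$. We may take $k_1\neq0$ and $k_2\ge0$, and we have $\chi^2\le a^2/2$. If $s\neq0$ and $b_s>1$, which is automatic for $s\ne-1$, then $\re(1/\tilde F_s)\ge\re(1/F_s)\ge b_s^2/(b_s-1)\ge4$. Consequently
\[
\re\tilde F_s>0,\qquad|\tilde F_s|\le\tfrac14,\qquad|\tilde F_s-F_s|\le\tfrac18a^2(b_s-1)^2.
\]
If $b_0\ge1$, then $b_{-1}\ge1$ and \eqref{disp} is impossible. Let $b_0<1$. The function $G(b)=\re\frac1{b(b+\lambda)}$ is positive and decreasing, with $G(1)\le1$. Hence $\re F_{\pm1}\le(b_{\pm1}-1)G(1)$. If $b_{-1}=1-t<1$, then $t\le2k_2$ and $b_{-1}^2\ge(a^2+\frac14)^2\ge a^2$. Therefore $|\chi^2\tilde F_{-2}|\le\frac t8|\re(1/F_{-1})|$, and
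\[
\re\tilde F_{-1}\le\frac{1-t/8}{(1+t/8)^2}\re F_{-1}\le-tG(1)+\tfrac38t^2.
\]
We have $b_1+b_{-1}-2=2b_0$, $(b_1-1)^2\le9b_0$ and $b_{-1}-1\le b_0$. In all cases, then, $\re(\tilde F_1+\tilde F_{-1})\le2b_0+2b_0^2+2k_2^2$. Now \eqref{disp} gives $\re\lambda\le-b_0+a^2(1-b_0^2)+k_2^2<0$, a contradiction.
\end{proof}

\begin{lemma}\label{long}
Let $R-\sqrt2$ and $K\ne0$ be small. Then $\cL(K)$ has exactly two eigenvalues with real part above $-\frac12$. Their joint spectral projection $\Pi_K$ satisfies
\[
\Pi_K=O(1),\qquad\Pi_K\cD=O(|K|),\qquad\cL(K)\Pi_K=O(|K|^2).
\]
One of them is a Squire eigenvalue. The other, $\Lambda(K)$, is real and at most $-|K|^2+(1+o(1))k_1^2$. If $\sigma_k=k_2/k_1$ and $\kappa/k_1$ are small, then
\begin{equation}\label{Lam}
\Lambda(K)/k_1^2=(\tfrac12R^2-1)-3k_1^2-9\sigma_k^2-(\kappa/k_1)^2+\cdots
\end{equation}
is analytic in $\frac12R^2-1$, $k_1^2$, $\sigma_k^2$, $(\kappa/k_1)^2$, and the omitted terms are at least quadratic in these variables.
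\end{lemma}

\begin{proof}
Uniformly in the direction of $K$, the operator $\cL(K)$ is a relatively bounded $O(|K|)$ perturbation of $u\mapsto u''-Ru_2\cos y\,e_1$, acting on fields with constant $u_2$ and mean $\bar u\perp K$. The kernel of this operator consists of the fields $\bar u-R\bar u_2\cos y\,e_1$. Its cokernel is given by the mean, and its other eigenvalues are at most $-1$. The mean of $\cD\sT$ is $O(|K|)$ times that of $\sT$, and the mean of $U\odot u$ vanishes on the kernel. This gives the three bounds.

The sum $\tilde F_1+\tilde F_{-1}$ is analytic in $b_0,k_2^2,\chi^2,\lambda$ and vanishes when $b_0=k_2=0$. With $t=b_0\pm2k_2$ we have $F_{\pm1}=t(1-2t-\lambda+O(t^2+|\lambda|^2))$ and $\tilde F_{\pm1}-F_{\pm1}=O(\chi^2t^2)$. So \eqref{disp} becomes
\[
\lambda=-|K|^2+\tfrac12R^2k_1^2\Big(1-3|K|^2-\lambda-\frac{8k_2^2}{|K|^2}+O(|K|^4+k_2^2+|\lambda|^2)\Big).
\]
The remaining claims follow from the implicit function theorem.
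\end{proof}

\subsection{The quadratic interaction}

In the region of \eqref{Lam}, the two small eigenvalues are at least $k_1^2/2$ apart. Let $\phi_K$ be the eigenvector of $\Lambda(K)$, normalized by $v_0=i$, and let $\psi_K$ be the dual functional. Apart from the exponential factors, $\phi_K$, $\psi_K$ and $\psi_K\cD/k_1$ are analytic in $(k_1,\sigma_k,\kappa/k_1)$, also at $k_1=0$. The field $\phi_k-\phi_{-k}$ is planar and real, and it has our rotation symmetry.

\begin{lemma}\label{quad}
Let $k=k'+k''$. Suppose that the first components and the slopes of these three vectors are $O(\epsilon)$, and that $R^2=2+O(\epsilon^2)$. Then
\[
Q(k',k''):=\psi_k\cD(\phi_{k'}\odot\phi_{k''})=k_1\big(4\sigma_k-\sigma_{k'}-\sigma_{k''}+O(\epsilon^2)\big).
\]
\end{lemma}

\begin{proof}
By \eqref{OS} and incompressibility, omitting the exponential,
\[
\phi_k=i\,(-\sigma_k-R\cos y,\ 1+ik_1R\sin y,\ 0)+O(\epsilon^2).
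\]
We have $\psi_ku=-i\sum l_sv_s$, where $(\Lambda+b_s)l_s=\chi(b_s-1)(l_{s-1}/b_{s-1}-l_{s+1}/b_{s+1})$. Up to $O(\epsilon^2)$, this gives $l_0=1$, $l_{\pm1}=R\sigma_k\pm\chi$ and $l_s=0$ otherwise. At the frequency $(k_1,\xi)$, the second component of $\cD\sT$ is
\[
-ik_1\frac{(k_1^2-\xi^2)\sT_{12}+k_1\xi(\sT_{22}-\sT_{11})}{k_1^2+\xi^2}.
\]
Denoting Fourier coefficients in $y$ by superscripts, we obtain
\[
\psi_k\cD\sT=-k_1\Big[\sT_{12}^0+\sigma_k(\sT_{22}^0-\sT_{11}^0)-\sum_\pm l_{\pm1}\sT_{12}^{\pm1}+O(\epsilon^2)\|\sT\|\Big].
\]
For $\sT=\phi_{k'}\odot\phi_{k''}$ we have $\sT_{12}^0=\sigma_{k'}+\sigma_{k''}+O(\epsilon^2)$, $\sT_{22}^0-\sT_{11}^0=R^2-2+O(\epsilon^2)$ and $\sT_{12}^{\pm1}=R+O(\epsilon)$. The formula follows.
\end{proof}

By symmetry, $Q$ is real and $Q(-k',-k'')=-Q(k',k'')$.

\subsection{A critical configuration of wave vectors}

Let $m$ be a large even integer. We use the parameters $(R,r_1,\sigma)$ and set
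\[
e=(1,\sigma),\qquad r=r_1e+(0,1/m),\qquad\Phi_r=\phi_r-\phi_{-r}.
\]
Until the end of Section \ref{sec:kink}, the letter $t$ denotes a coordinate along $e$. Define
\[
\nu_0=\lim_{t\to0}\Lambda(te)/t^2,\qquad\nu_1=\partial_t\Lambda(r+te)|_{t=0},\qquad\mu=\Lambda(r).
\]
Let $q_0,q_1,q_2$ be the limits of $Q(te,t'e)/(t+t')$, $Q(te,r)$ and $Q(r+te,-r)/t$ as $t,t'\to0$. Finally, the Landau coefficient of the roll $\Phi_r$ is
\[
g=-\psi_r\cD(\Phi_r\odot h_r),\qquad h_r=-\tfrac12\cL^{-1}\cD(\Phi_r\odot\Phi_r).
\]

\begin{lemma}\label{config}
For large $m$, there is a point $(R,r_1,\sigma)$, with $R^2=2+8/m+O(m^{-2})$, at which $(\nu_0,\nu_1,\mu)$ vanishes and has an invertible derivative. At this point:
\begin{itemize}
\item[(i)] For $l\in\Z$ and $t,\kappa\in\R$, the spectrum of $\cL(lr+te,\kappa)$ lies in $\re\lambda<0$, unless $\kappa=0$ and $lr+te\in\{0,\pm r\}+\Z(0,1)$.
\item[(ii)] There are $\beta,d,D_0,D_1>0$ such that $\Lambda(te,\kappa)\sim-\beta t^4-D_0\kappa^2$ as $t,\kappa/t\to0$, and $\Lambda(r+te,\kappa)\sim-dt^2-D_1\kappa^2$ as $t,\kappa\to0$.
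\item[(iii)] We have $q_0\ne0$, $q_1q_2<0$ and $g>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\epsilon=2/\sqrt m$, $R^2=2(1+p\epsilon^2)$, $k_1=\epsilon X/\sqrt3$, $\sigma=\epsilon S/3$ and $b=3\sqrt3/4$. On the line $lr+\R e$, formula \eqref{Lam} gives
\[
3\epsilon^{-4}\Lambda=f_l+O(\epsilon^2),\qquad f_l=pX^2-X^4-(lb+SX)^2,
\]
with derivatives, wherever $X$ and $l/X$ are bounded. The map $(p-S^2,\partial_Xf_1,f_1)$ vanishes at $(p,X,S)=(1,\sqrt3/2,-1)$, with Jacobian determinant $81/4$. The implicit function theorem gives the required point.

By Lemmas \ref{stable} and \ref{long} and continuity, spectrum in $\re\lambda\ge0$ can occur only when $k_1$, $\sigma_k$ and $\kappa/k_1$ are $O(\epsilon)$. In that region $\Lambda$ decreases with $\kappa^2$. On the line $l=0$, the quotient $\Lambda/k_1^2$ decreases with $k_1^2$ and tends to $0$ at the origin. For $l\ne0$, the limit $f_l=-X^4+2lbX-l^2b^2$ has a unique nondegenerate maximum, equal to $\frac{27}{16}(|l|^{4/3}-l^2)$. This proves (i) and (ii).

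We have $\sigma\sim-\epsilon/3$ and $\sigma_r\sim\epsilon/6$. Lemma \ref{quad} gives $q_0\sim-\frac23\epsilon$, $q_1\sim\frac56\epsilon r_1$ and $q_2\sim-\frac53\epsilon$. Next, $r_2\sim\epsilon^2/12$ and $\Lambda(2r)\sim-\frac94\epsilon^4$. Apart from its component along $\phi_{2r}-\phi_{-2r}$, the field $h_r$ is $O(1)$, and $\psi_r\cD=O(\epsilon)$. Hence
\[
g=\frac{Q(r,r)\,Q(2r,-r)}{2|\Lambda(2r)|}+O(\epsilon)=\frac{4r_2^2}{|\Lambda(2r)|}+O(\epsilon)=\frac1{81}+O(\epsilon).\qedhere
\]
\end{proof}

\section{Construction of the chaotic kink}\label{sec:kink}

We fix $m$, and all constants may depend on it. For a large odd integer $J$, put
\[
\delta=mr_1/J,\qquad\Gamma=\Z r+\Z\,\delta e .
\]
Then $mr-J\delta e=(0,1)\in\Gamma$. The wave vector $lr+j\delta e$ has a \emph{sector} $j$ modulo $J$ and a \emph{parity} $l$ modulo $2$. Both are preserved by $\cL$. The words even and odd, applied to fields, refer to this parity. Let $\mathcal T$ be the translation acting as $(-1)^l$.

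Set $\gamma=-2q_1q_2/d>0$. Given $(\nu,\rho,\theta)$ in a compact subset of $\R\times(0,\infty)\times(0,1)$, Lemma \ref{config} lets us choose $(R,r_1,\sigma)$, at distance $O(\delta)$ from the critical point, so that
\begin{equation}\label{param}
\nu_0=\nu\delta^2,\qquad\nu_1=-d\theta\delta,\qquad\mu=\rho\Big(\frac{2gD_1}{D_0\gamma\theta}\Big)^{1/2}\delta^{9/2}.
\end{equation}
All limits below are taken as $J\to\infty$, uniformly in $(\nu,\rho,\theta)$.

\subsection{Existence of the kink}

\begin{lemma}\label{kink}
There is a kink $u_*$ in sector $0$, depending continuously on the parameters. It is fixed by the composition $\mathcal R$ of $\mathcal T$ with the reflection $z\mapsto-z$, and
\[
u_*^{\rm odd}=a\Phi_r+O(\mu),\qquad u_*^{\rm even}=a^2h_r+O(\mu^{3/2}),\qquad a(z)=\sqrt{\frac\mu g}\tanh\Big(\sqrt{\frac\mu{2D_1}}\,z\Big).
\]
Here $g$ and $D_1=-\frac12\partial_\kappa^2\Lambda(r)$ are evaluated at the current parameters. Each $z$-derivative of a remainder gains a factor $\sqrt\mu$.
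\end{lemma}

\begin{proof}
We use the spatial center manifold reduction for steady flows in a cylinder \cite{IMD,HI}. Sector $0$ corresponds to the lattice $\Z r+\Z(0,1)$, which does not degenerate as $J\to\infty$. On it, write the steady equations as a first-order system in $z$ for the mean-zero unknowns $(u,\partial_zu_1,\partial_zu_2,p)$. The Stokes symbol gives the required resolvent bound $O(1/|\kappa|)$ at $i\kappa$ for large real $\kappa$. Also, $i\kappa$ is an eigenvalue exactly when some $\cL(lr,\kappa)$ is singular. By Lemma \ref{config} and the rotation symmetry, the center spectrum at the critical point is a Jordan block of size two at $0$.

The reduced equation for the amplitude $A$ of $\Phi_r$ is odd under $\mathcal T$ and reversible. Its coefficients are determined by the dispersion relation and by the planar rolls, so it reads
\[
D_1A''+\mu A-gA^3=A\cdot O\big(\mu^2+A^4+(A')^2\big).
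\]
After rescaling, this is an $O(\mu)$ perturbation of the equation solved by $a$. The unstable manifold of the negative saddle crosses $A=0$ transversally. Reflecting it by $A(z)\mapsto-A(-z)$ gives a heteroclinic orbit $A=a+O(\mu^{3/2})$. The expansions follow from the Taylor expansion of the center manifold.
\end{proof}

\subsection{Reduction to harmonic oscillators}

The operator $\cA$ preserves sectors. In sector $0$, let $P$ be the Fourier multiplier equal to $\phi_K\psi_K$ for $K=(\pm r,\kappa)$ with $|\kappa|\le c$, and zero elsewhere. In sector $j\ge1$, with $t=j\delta$ small, let $P$ equal $\phi_K\psi_K$ for $K=(te,\kappa)$ with $|\kappa|\le ct$, and zero elsewhere. Here $c$ is a small constant. Sector $-j$ is determined by sector $j$ through the symmetry.

In each case $Pu=\phi V$ is described by one band-limited scalar function $V(z)$, which we call the amplitude of $u$. Set
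\[
Wu=u_*\odot u,\qquad G=(\lambda-\cL)^{-1}(I-P)\cD,\qquad\Theta=\psi_KP\cD.
\]
If $\|G\|\|W\|<1$, the equation $(\lambda-\cA)u=\cD\sT$ is equivalent to
\begin{equation}\label{schur}
u=(I-GW)^{-1}(\phi V+G\sT),\qquad\cM(\lambda)V=\Theta(I-WG)^{-1}\sT,
\end{equation}
where $\cM(\lambda)=\lambda-\Lambda(K)-\Theta W(I-GW)^{-1}\phi$ is the Schur complement. The spectrum of $\cA$ is then the set where $\cM$ is not invertible, with the same multiplicities. By the operator Rouch\'e theorem \cite{GS}, the total multiplicity inside a contour is unchanged by a holomorphic perturbation $E$ with $\|E\cM^{-1}\|<1$ on the contour.

We use the $H^2$ norm over a period cell of sector $0$, and the $L^2$ norm in $Z=\delta^2z$. The bounds on $W$, $G$, $\phi$ and $\Theta$ below also hold with $H^1$ in $Z$, which gives an algebra. By Lemma \ref{kink}, the part of $W$ that changes parity is $O(\delta^{9/4})$, and the part that preserves it is $O(\delta^{9/2})$.

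\begin{lemma}\label{sec0}
In sector $0$, the spectrum of $\cA$ in $\re\lambda\ge-\mu$ is the simple eigenvalue $0$, with eigenvector $\Phi_0=\partial_zu_*$. The cokernel of $\cM(0)$ is spanned by a function $\Psi$ which is uniformly bounded, tends to $1$ locally uniformly in $Z$, and has $\|\Psi\|=O(\delta^{-1/8})$.
\end{lemma}

\begin{proof}
Here $G,\Theta=O(1)$. By parity, the leading terms of $\Theta W(I-GW)^{-1}\phi$ are linear in $u_*^{\rm even}$ or quadratic in $u_*^{\rm odd}$. With the multipliers frozen at $\lambda=\kappa=0$, they add up to $-3ga^2$, the derivative of $-ga^3$. The error is at most $C\mu\|(\sqrt\mu+|\lambda|^{1/2}+|\partial_z|)V\|$.

In the variable $x=\sqrt{\mu/2D_1}\,z$, the operator $\cM/\mu$ therefore converges in the norm resolvent sense to $\lambda/\mu-\frac12\partial_x^2-1+3\tanh^2x$. The spectrum of $-\frac12\partial_x^2-1+3\tanh^2x$ below $\frac32$ is the simple eigenvalue $0$, with eigenfunction $\operatorname{sech}^2x$. So there is exactly one eigenvalue, and it is $0$ by translation invariance. Finally, $\Psi\to\operatorname{sech}^2x$ in $H^1(dx)$, and $x$ is of order $\delta^{1/4}Z$.
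\end{proof}

Put $\sa(Z)=\delta^{-5/2}a(z)$. By \eqref{param}, we have
\begin{equation}\label{pot}
\sa(Z)\to\frac{\rho Z}{\sqrt{D_0\gamma\theta}},\qquad c\min(|Z|,\delta^{-1/4})\le|\sa(Z)|\le C|Z|.
\end{equation}
We say that amplitudes \emph{converge well} if they converge in $L^2$ while $\|\partial_ZV\|+\|\sa V\|$ stays bounded.

\begin{lemma}\label{secj}
There is $j_0$ such that the sectors $j_0\le j<J/2$ have no spectrum in $\re\lambda\ge-\delta^4$. For each fixed $j\ge1$, the spectrum of $\delta^{-4}\cA$ in $\re\hat\lambda>-1$ converges, with multiplicities, to that of $-H_j$, where $H_j$ is given by \eqref{osc}. Away from this limit spectrum, $\delta^4\cM(\delta^4\hat\lambda)^{-1}f_\delta$ converges well to $(\hat\lambda+H_j)^{-1}f$ whenever $f_\delta\to f$ in $L^2$, locally uniformly in $\hat\lambda$.
\end{lemma}

\begin{proof}
Let $\re\lambda\ge-\delta^4$ and $t=j\delta$, and fix a small $t_0>0$. If $t_0\le t\le J\delta/2$, the sector stays away from the exceptional points of Lemma \ref{config}(i). Then $(\lambda-\cL)^{-1}\cD$ is uniformly bounded, and a Neumann series shows that there is no spectrum.

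Let $\delta\le t\le t_0$. Since $\theta<1$, we have
\[
\Lambda(\pm r+te)=-d\,t(t\pm\theta\delta)(1+O(t)),\qquad\Lambda(\pm r+te,\kappa)\le-c'(t^2+\kappa^2)
\]
for small $\kappa$. Near $K=0$, the small eigenvalues not removed by $P$ have real part at most $-c'|K|^2$. By the three bounds of Lemma \ref{long}, they contribute $O(1/|K|)$ to $G$. All other modes are uniformly damped. Therefore
\begin{equation}\label{G}
\|G^{\rm even}\|\le C/t,\qquad\|G^{\rm odd}\|\le C/t^2,\qquad\|\Theta\|\le Ct,
\end{equation}
and $\|G\|\|W\|=O(\delta^{1/4})$. For $u=(I-GW)^{-1}\phi V$, separating the parities gives
\begin{equation}\label{crude}
\|u^{\rm odd}\|\le C\delta^{9/4}t^{-2}\|V\|,\qquad\|u^{\rm even}-\phi V\|\le C\delta^{3/2}\|V\|.
\end{equation}
We now freeze the multipliers. We have $\phi_{(te,\kappa)}=\phi_{te}+O(|\kappa|/t)$. For $k=\pm r+te$ and all $\kappa$,
\[
(\lambda-\cL(k,\kappa))^{-1}\cD=-\frac{\phi_k\psi_k\cD}{\Lambda(k)}+O\Big(\frac{t^2+|\lambda|^{1/2}+|\kappa|}{t^3}\Big).
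\]
A derivative falling on $a$ costs $\sqrt\mu\le t^2$. With $[V]=\|(t^2+|\lambda|^{1/2}+|\partial_z|)V\|$, we obtain
\begin{equation}\label{side}
u^{\rm odd}=\sum_\pm\frac{q_1aV}{d\,t(t\pm\theta\delta)}\,\phi_{\pm r+te}+O\big(\delta^{9/4}t^{-3}[V]\big).
\end{equation}
The symbol of $\Theta$ is $\psi_{te}\cD+O(|\kappa|)$, and $\psi_{te}\cD(\Phi_r\odot\phi_{\pm r+te})=\mp tq_2+O(t^2)$. Denoting the frequency cutoff by $\Pi$, we find
\[
\Theta Wu=\frac{q_1q_2}d\Big(\frac1{t-\theta\delta}-\frac1{t+\theta\delta}\Big)\Pi a^2V+O\big(\delta^{9/2}t^{-2}[V]\big).
\]
This means that $\delta^{-4}\cM(\delta^4\hat\lambda)=\hat\lambda+H_j^\delta+E$, where
\begin{gather*}
H_j^\delta=-\delta^{-4}\Lambda(j\delta e,-i\delta^2\partial_Z)+\frac{\gamma\theta}{j^2-\theta^2}\,\Pi\,\sa^2,\\
\|EV\|\le C\delta^{1/2}\big(\|\partial_ZV\|+(1+|\hat\lambda|^{1/2})\|V\|\big).
\end{gather*}
The operator $H_j^\delta$ is self-adjoint on the range of $\Pi$. The symbol of its first term, at frequency $\xi$, is at least $\frac12(D_0\xi^2+\beta j^4)-\nu j^2$. It tends to $D_0\xi^2+\beta j^4-\nu j^2$ locally uniformly. Hence $E(\hat\lambda+H_j^\delta)^{-1}=O(\delta^{1/2})$ at any fixed distance from the spectrum of $-H_j^\delta$, uniformly in $j$. This settles large $j$.

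For fixed $j$, \eqref{pot} shows that families with bounded quadratic form are precompact in $L^2$. Testing against functions with Fourier transform in $C_c^\infty$ identifies the limit equation. Thus $H_j^\delta\to H_j$ in the norm resolvent sense, with the stated bounds. Rouch\'e's theorem completes the proof.
\end{proof}

\subsection{Three neutral modes}

The eigenvalues of $-H_j$ are $\nu j^2-\beta j^4-\rho(2p+1)(j^2-\theta^2)^{-1/2}$, $p\ge0$. We select $p=0,3,1$ for $j=1,2,3$ respectively. With $s=\theta^2$, the selected eigenvalues are $j^2(\nu-\beta j^2-\rho E_j)$, where
\[
E_1=\frac1{\sqrt{1-s}},\qquad E_2=\frac7{4\sqrt{4-s}},\qquad E_3=\frac1{3\sqrt{9-s}}.
\]

\begin{lemma}\label{triple}
The selected eigenvalues have a nondegenerate common zero $(\nu,\rho,\theta)$ with $\rho>0$ and $0<\theta<1$. At this point, $H_j>0$ for $j\ge4$. The normalized eigenfunctions $\varphi_1,\varphi_2,\varphi_3$ are even, odd and odd in $Z$, and
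\[
I_1=\int\varphi_1\varphi_2\varphi_3\,dZ\ne0,\qquad I_2=\int\varphi_1^2\varphi_2'\,dZ\ne0.
\]
\end{lemma}

\begin{proof}
The numbers $E_j$ depend affinely on $j^2$ exactly when
\[
f(s):=5E_1-8E_2+3E_3=\frac5{\sqrt{1-s}}-\frac{14}{\sqrt{4-s}}+\frac1{\sqrt{9-s}}=0.
\]
We have $f(0)<0$, $f(1^-)=\infty$ and $2f'\ge5-14\cdot3^{-3/2}>0$. So $f$ has a simple root in $(0,1)$. At this root take $\rho=8\beta/(E_1-E_3)$ and $\nu=\beta+\rho E_1$. The derivatives of $(\nu-\beta j^2-\rho E_j)_j$ in $\nu$ and $\rho$ span the plane orthogonal to $(5,-8,3)$. The derivative in $s$ is transverse to it because $f'\ne0$. Since $E_1>1$ and $E_3<\frac18$, we have $\nu-16\beta=\rho E_3-7\beta<0$, which gives $H_j>0$ for $j\ge4$.

Put $\alpha_j=\rho/(D_0\sqrt{j^2-s})$, so that $\alpha_1>\alpha_2$. Up to constants, $\varphi_1,\varphi_2,\varphi_3$ are $e^{-\alpha_1Z^2/2}$, $(2\alpha_2Z^3-3Z)e^{-\alpha_2Z^2/2}$ and $Ze^{-\alpha_3Z^2/2}$. After an integration by parts in $I_2$, both integrals are nonzero multiples of
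\[
\int(2\alpha_2Z^4-3Z^2)e^{-\alpha Z^2/2}dZ=\frac3\alpha\sqrt{\frac{2\pi}\alpha}\Big(\frac{2\alpha_2}\alpha-1\Big),
\]
with $\alpha=\alpha_1+\alpha_2+\alpha_3$ and $\alpha=2\alpha_1+\alpha_2$ respectively. In both cases $\alpha>2\alpha_2$.
\end{proof}

Let $\mathcal P$ be a small closed ball around this point. For large $J$, Lemma \ref{secj} gives eigenvalues $\lambda_1,\lambda_2,\lambda_3$ of $\cA$, simple in their sectors and continuous on $\mathcal P$. They are real, because complex conjugation composed with the rotation preserves each sector. By the Brouwer degree, $(\lambda_1,\lambda_2,\lambda_3)$ covers a neighborhood of $0$. Its zeros tend to the center of $\mathcal P$. At a zero, the spectrum of $\cA$ on $i\R$ is the isolated eigenvalue $0$, with real eigenvectors $\Phi_0,\Phi_1,\Phi_2,\Phi_3$ and no Jordan blocks. We normalize $\Phi_j$, for $j\ge1$, so that its amplitude $V_j$ converges well to $\varphi_j$.

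\subsection{The equation on the center manifold}

\begin{lemma}\label{coeffs}
For large $J$, the equation for $\zeta\Phi_0+\sum w_j\Phi_j$ has the form \eqref{cm} near each zero of $(\lambda_1,\lambda_2,\lambda_3)$, with $c_0\ne0$ and $c_1c_2>0>c_1c_3$.
\end{lemma}

\begin{proof}
\emph{Form of the equation.} Sectors add under multiplication. A monomial $\zeta^pw_{j_1}\cdots w_{j_k}$ can thus occur in the equation of sector $j$ only if $\pm j_1\pm\dots\pm j_k\equiv j$ modulo $J$. Also, $\mathcal R$ acts by $(\zeta,w_1,w_2,w_3)\mapsto(-\zeta,w_1,-w_2,-w_3)$. These two rules leave only the terms in \eqref{cm}. By continuity, it suffices to compute the coefficients at a zero.

\emph{Quadratic terms.} Let $\sT$ be the sector $j$ part of $\Phi_k\odot\Phi_l$, where $j,k,l\in\{1,2,3\}$ and $j=k\pm l$. By \eqref{crude}, its even part is $O(1)$ and its odd part is $O(\delta^{1/4})$. By \eqref{G}, the field $(I-GW)^{-1}G\sT$ has even part $O(\delta^{-1})$ and odd part $O(\delta^{-7/4})$. Hence the source in \eqref{schur} is
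\begin{equation}\label{source}
\Theta\sT+O(\delta^{3/2})=\delta\big(\pm jq_0\varphi_k\varphi_l+o(1)\big).
\end{equation}
Taking the residue at $\lambda=0$ with Lemma \ref{secj}, we get
\[
(c_1,c_2,c_3)=\delta q_0I_1\big((-1,-2,3)+o(1)\big).
\]

\emph{The drift.} Let $h_1$ be the part in sectors $\pm1$ of the $w_1w_2$ term of the center manifold. Let $h_2$ be the part in sectors $\pm2$ of its $w_1^2$ term. Then $c_0$ is the $\Phi_0$-component of $\cD(\Phi_1\odot h_1+\Phi_2\odot h_2)$.

The fields $h_1,h_2$ are the regular parts at $\lambda=0$ of the resolvent applied to $\cD(\Phi_1\odot\Phi_2)$ and $\frac12\cD(\Phi_1\odot\Phi_1)$ in these sectors. By \eqref{source} and Cauchy's formula, the amplitude $\tilde V_j$ of $\delta^3h_j/q_0$ converges well to a function $\chi_j$ with
\[
H_1\chi_1=-\varphi_1\varphi_2,\qquad H_2\chi_2=\varphi_1^2.
\]
For both $\Phi_j$ and $\delta^3h_j/q_0$, the odd part is given by \eqref{side} with error $O(\delta^{5/4})$. The even part is the amplitude times $\phi_{j\delta e}-\phi_{-j\delta e}$, with error $O(\delta)$. Now let $\sT$ be the sector $0$ part of $\Phi_j\odot\delta^3h_j/q_0$. In sector $0$, the source in \eqref{schur} is
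\[
-2q_1\sum_\pm\frac{q_1aV_j\tilde V_j}{d\,\delta^2j(j\pm\theta)}+O(\delta^{5/4})=-\frac{4q_1^2\delta^{1/2}}d\,\frac{\sa V_j\tilde V_j}{j^2-\theta^2}+O(\delta^{5/4}).
\]
The $\Phi_0$-component of $\cD\sT$ is a fixed nonzero multiple of the integral of this source against $\Psi$. By Lemma \ref{sec0}, the error contributes $O(\delta^{9/8})=o(\delta^{1/2})$. So $c_0\ne0$ for large $J$, provided that
\[
\sum_{j=1,2}\frac1{j^2-\theta^2}\int Z\varphi_j\chi_j\,dZ\ne0.
\]
Differentiating $H_j\varphi_j=0$ gives $H_j\varphi_j'=-\dfrac{2\rho^2Z\varphi_j}{D_0(j^2-\theta^2)}$. The sum is therefore $-D_0/(2\rho^2)$ times
\[
\sum_{j=1,2}\int\varphi_j'H_j\chi_j\,dZ=\int(\varphi_1^2\varphi_2'-\varphi_1\varphi_1'\varphi_2)\,dZ=\tfrac32I_2\ne0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $m$ and then $J$ large, so that $\sqrt2<R<\sqrt2+\eta$ and $|u_*|\le\eta/2$ on $\mathcal P$. We have verified Assumption \ref{ass}. Since $(\nu,\rho,\theta)$ are local coordinates for $(R,r)$, Theorem \ref{crit} applies on an open set of pairs $(R,r)$. This set contains $I\times\{r\}$ for some open interval $I$ and some $r\in\mathbb Q^2$. Then $\delta e=(mr-(0,1))/J$ is rational too, so $\Gamma\subset n^{-1}\Z^2$ for some $n$. Lifting the solutions to $\T_n^2$ gives (a) and the lower bound in (b). The upper bound was proved for any fixed cross-section.
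\end{proof}

\section{Conclusion}

We have shown that the Navier-Stokes equations with the Kolmogorov force produce information at a rate proportional to the length of the domain, through solutions that are smooth for all time. The result has clear limits. The domain is extended in one direction, the cross-section is large, and the constants are not explicit. The chaotic solutions are unstable, since $H_2$ and $H_3$ have negative eigenvalues, so we make no claim about typical initial data. On the other hand, Assumption \ref{ass} involves only one steady front, its spectrum and four coefficients. It is thus a natural target for validated computations in other flows.

\section{Appendix: proof of Lemma \ref{horse}}

The notation here is independent of the previous sections. Take $(\mu_1,\mu_2,\mu_3)=(-\varepsilon/(2M^2),-1-M,-1+M)$ and
\[
w_1=M+\frac\xi{2M},\qquad w_2=\frac y{\sqrt{2M}},\qquad w_3=\frac{y+p/M}{\sqrt{2M}}.
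\]
As $M\to\infty$, the $w$-equations converge in $C^1_{\rm loc}$ to
\begin{equation}\label{sf}
\dot y=-y+p,\qquad\dot p=-p-\xi y,\qquad\dot\xi=y^2-\varepsilon,
\end{equation}
and $w_1^2w_2$ is a positive multiple of $y+o(1)$. Hyperbolic sets persist. It therefore suffices to find, for small $\varepsilon>0$, a horseshoe of \eqref{sf} with periodic orbits on which $\oint y\,dt$ takes both signs. The mechanism combines delayed loss of stability \cite{N} with a long rotation around the $\xi$-axis. Put $Y=(y,p)$. The system is symmetric under $Y\mapsto-Y$, and $x=e^ty$ solves
\begin{equation}\label{lin}
\ddot x+\xi(t)x=0.
\end{equation}

\subsection{The fast orbits}

Let $\varepsilon=0$. For large $s$, let $\Gamma_s$ be the unstable orbit of $(0,0,-s)$ that starts with $y>0$. We claim that it converges to a point $(0,0,\Xi(s))$, with
\begin{equation}\label{Xi}
cs\le\Xi(s)=o(s^{3/2}),\qquad\int_{\Gamma_s}y\,dt>0.
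\end{equation}
Rescaling $(y,p,\xi,t)$ by $(s^{3/4},s^{5/4},s,s^{-1/2})$ moves the starting point to $\xi=-1$ and makes the damping $s^{-1/2}$. Without damping, $y$ increases until $\xi$ becomes positive. Writing then $y=A\cos\vartheta$ and $p=-\sqrt\xi A\sin\vartheta$, we have
\[
\frac d{dt}A^2=-\frac{A^4\sin^22\vartheta}{4\xi},\qquad\dot\vartheta=\sqrt\xi+O(1/\xi),\qquad0\le\dot\xi\le A^2.
\]
If $\xi$ is bounded, then $y\in L^2$ and $A\to0$. Otherwise $\xi\to\infty$ at most linearly, so $\int\xi^{-1}\sin^22\vartheta\,dt=\infty$ and again $A\to0$. By continuous dependence, $\Gamma_s$ reaches a point where, in the original variables, $cs\le\xi=o(s^{3/2})$ and $A^2=o(s^{3/2})$. From there on $\frac d{dt}A^2\le-2A^2$, which proves the first claim.

Since $\xi$ increases, we can apply Sturm comparison in \eqref{lin} after reflecting about a zero of $x$. It shows that each arch of $|y|$ has smaller area than the preceding one. This proves the second claim.

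The half-line $Y=0$, $\xi>0$ is normally attracting. So $\Xi$ is smooth, and $\partial_sY\to0$, $\partial_s\xi\to\Xi'(s)$ as $t\to\infty$. Fix a short interval $\mathcal I=[s_1,s_2]$, with $s_1$ large, on which $\Xi'\ne0$.

\subsection{The return map}

We take $\varepsilon\ll\iota\ll\eta\ll1$. For $\xi\le-3$, put $\kappa=\sqrt{-\xi}$, $a=p+\kappa y$ and $b=p-\kappa y$. On the sections $\Sigma_\pm=\{a=\pm\eta\}$ choose coordinates $(s,n)$, with $s=-\xi+O(\eta^2)$, so that $\pm\Gamma_s$ passes through $(s,0)$. Let $\mathcal R_\pm=\mathcal I\times[-\iota^2,\iota^2]$. Call a tangent vector horizontal if $|dn|\le\iota|ds|$.

Let $F$ be the vector field and $v$ a solution of the variational equation. The components $\tilde y,\tilde p,\omega$ of $F\wedge v$, obtained by applying $d\xi\wedge dy$, $d\xi\wedge dp$ and $dy\wedge dp$, satisfy
\begin{equation}\label{biv}
\dot{\tilde y}=-\tilde y+\tilde p,\qquad\dot{\tilde p}=-\tilde p-\xi\tilde y+2y\omega,\qquad\dot\omega=-2\omega+y\tilde y.
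\end{equation}
Put $\tilde Y=(\tilde y,\tilde p)$. For $v=\partial_s\Gamma_s$ we have $\tilde Y=-\Xi'(s)\dot Y+o(|Y|)$ and $\omega=o(|Y|)$ as $t\to\infty$. Moreover $\det(Y,\dot Y)=-(p^2+\xi y^2)$. Now start from a point of $\mathcal R_\pm$ with a horizontal unit vector. After a fixed time, which we relabel $t=0$, we get
\[
|Y|\le\eta,\qquad\xi=\Xi(s)+O(\eta),\qquad|\omega|\le|\tilde Y|.
\]
Here $|Y|$ and $|\tilde Y|$ are bounded below independently of $\varepsilon$. The angle between their directions is bounded below independently of $\eta$ and $\varepsilon$.

\emph{Slow passage.} Let $t_*$ be the first time at which $\xi=-4$. Let $\Phi(t)$ be the fundamental matrix of \eqref{lin}, so that $\det\Phi=1$ and $Y=e^{-t}\Phi Y(0)$. While $\xi\ge1$, the energy $\dot x^2+\xi x^2$ changes by a factor of at most $\exp\int|\dot\xi|$. The range $-4\le\xi\le1$ lasts about $5/\varepsilon$, with growth rate at most $3$. As $\Xi$ is large, a continuity argument gives, on $[0,t_*]$,
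\[
\|\Phi^{\pm1}(t)\|\le Ce^{t/10},\qquad\xi=\Xi(s)-\varepsilon t+O(\eta),
\]
and $\dot\xi\sim-\varepsilon$ once $\xi\le1$. For $Z=e^t\Phi^{-1}\tilde Y$ and $\Omega=e^{2t}\omega$, system \eqref{biv} yields $|\dot Z|\le C\eta e^{-9t/5}|\Omega|$ and $|\dot\Omega|\le C\eta e^{t/5}|Z|$. Hence $Z(t_*)=Z(0)+O(\eta)|Z(0)|$. At time $t_*$ we also have $|\omega|\ll|\tilde Y|$ and $|Y|,|\tilde Y|\ge e^{-2t_*}$.

Call an initial vector for \eqref{lin} \emph{recessive} if $x\dot x\le0$ at $t_*$. The energy decreases for $0\le\xi\le1$, so a unit initial vector has size $O(1/\varepsilon)$ at $\xi=0$. For $\xi\le0$, the product $x\dot x$ increases. For a recessive vector it is thus nonpositive throughout this range. Then $|x|+|\dot x|$ decreases, at rate at least $1$ when $\xi\le-1$, and is $O(e^{-c/\varepsilon})$ at $t_*$. Since $\det\Phi=1$, any two recessive vectors are almost parallel. Consequently, if $Y(0)$ is recessive, then $Z(t_*)$ is not.

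\emph{Exit.} Follow the orbit after $t_*$ as long as $|a|\le\eta$ and $\xi\ge-s_2-1$. We have
\[
\dot a=(\kappa-1)a+\dot\kappa y,\qquad\dot b=-(\kappa+1)b-\dot\kappa y.
\]
Define $\tilde a,\tilde b$ from $\tilde Y$ in the same way. The cones $|b|\le|a|$ and $\max(|\tilde b|,|\omega|)\le|\tilde a|$ are forward invariant. Inside them, $|a|$ and $|\tilde a|$ grow at rate at least $\kappa/3$. Outside them, $|b|$ and $\max(|\tilde b|,|\omega|)$ decay at rate at least $1$. In particular, $\int|Y|\,dt=O(\eta)$ and $\xi=-4-\varepsilon(t-t_*)+O(\eta^2)$. By \eqref{Xi}, the growth inside a cone from time $t_*$ until $\xi=-s_1/2$ is at least
\[
\exp(cs_1^{3/2}/\varepsilon)\gg e^{3t_*}.
\]
Note that $x\dot x>0$ means $|b|<|a|$. So if $Y(0)$ is not recessive, the orbit reaches $\Sigma_\pm$ \emph{early}, before $\xi=-s_1/2$, with the sign of $y(t_*)$.

Suppose instead that the orbit reaches $\Sigma_\pm$ at $(s',n')$ with $s'\in\mathcal I$. Then $Y(0)$ is recessive. Hence $F\wedge v$ lies in its cone from time $t_*$ on, and its final size tends to infinity as $\varepsilon\to0$. Measure time from the exit and let $\varepsilon\to0$. Any limit orbit stays near the axis for all negative times, so it is some $\pm\Gamma_{s'}$. The limit of the normalized $F\wedge v$ stays in its cone for all negative times. Such a solution of \eqref{biv} is unique up to a factor. Indeed, these solutions decay backward in time, whereas a nonzero combination of them with $\tilde a(0)=0$ would grow. The limit is therefore the tangent plane of the surface $\bigcup_s\pm\Gamma_s$. We conclude that, uniformly over these returns,
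\begin{equation}\label{cone}
n'=o(1),\qquad dn'=o(ds'),\qquad|ds'/ds|\to\infty\quad\text{on horizontal vectors}.
\end{equation}

\subsection{The horseshoe}

By Sturm comparison, $y$ has $\frac2{3\pi\varepsilon}(\Xi(s)^{3/2}+O(\eta))$ zeros in $[0,t_*]$. Let the initial point move along $n=0$ over the middle third of $\mathcal I$. Since $\Xi'\ne0$, the vector $Y(t_*)$ winds many times around $0$. So there is a segment whose endpoints exit early, one through $\Sigma_+$ and one through $\Sigma_-$.

Exits are transverse, so leaving through a given section before $\xi=-s_2-1$ is an open condition. Move inward from either endpoint. By connectedness, the exit keeps its sign up to a first point whose orbit reaches $\xi=-s_2-1$. On the way, $s'$ sweeps all of $\mathcal I$.

By \eqref{cone}, the level curves of $s'$ satisfy $|ds|\le|dn|/\iota$. They therefore cross the rectangle from bottom to top, moving by at most $\iota$ in $s$ from the line $n=0$. Thus each of $\mathcal R_\pm$ contains two vertical strips, which are mapped onto horizontal strips crossing $\mathcal R_+$ and $\mathcal R_-$ respectively. Horizontal cones are strictly preserved and expanded. The divergence of \eqref{sf} is $-2$, so the return map contracts area, and the complementary cones are expanded by its inverse. These are the Conley-Moser conditions \cite[Chapter III]{M}, which give a hyperbolic set conjugate to the full two-shift.

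Its fixed points in $\mathcal R_\pm$ correspond to periodic orbits with $\oint y\,dt=\pm\int_{\Gamma_s}y\,dt+O(\eta)$ for some $s\in\mathcal I$. By \eqref{Xi}, these have opposite signs. \qed

\end{document}
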